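\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}_p}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Aut}{\operatorname{Aut}}

\title[Open homomorphisms of tempered fundamental groups]{Open homomorphisms of tempered fundamental groups and dominant morphisms to $p$-adic hyperbolic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

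\begin{document}

\begin{abstract}
If $S$ is a smooth quasi-projective variety and $X$ is a hyperbolic curve over $\Qb$, then a dominant morphism of $\Q_p$-schemes $S\to X$ induces an outer class of open homomorphisms between the geometric tempered fundamental groups. We show that this correspondence is bijective. This is the Hom-form of Grothendieck's anabelian conjecture over an algebraically closed $p$-adic field: no Galois action is part of the data, and $S$ has arbitrary dimension. The proof compares the evaluation of Hodge--Tate forms at a point and at the doubled point.
\end{abstract}

\maketitle

{\footnotesize\tableofcontents}

\section*{Introduction}

The Hom-form of Grothendieck's anabelian conjecture asserts that dominant morphisms from a smooth variety to a hyperbolic curve correspond to open homomorphisms of fundamental groups. Mochizuki proved it over sub-$p$-adic fields, for homomorphisms compatible with the Galois action \cite{M1}. That action cannot be omitted, since the geometric \'etale fundamental group of a curve depends only on its topological type.

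In \cite{An}, Andr\'e studied a finer invariant of a variety $S$ over $\Qb$, its geometric tempered fundamental group $\Pi_S$. It accounts both for the finite \'etale covers of $S$ and for the topological covers of their Berkovich spaces. For curves, a tempered Hom-form is proved in \cite{M2}, Thm.~6.4, again in the presence of the Galois group of a local field.

Without a Galois action, the results in the literature concern \emph{isomorphisms} between the groups of two hyperbolic curves. Such an isomorphism preserves the dual graph of the stable reduction (\cite{M2}, Cor.~3.11), and also its metric in the case of Mumford curves \cite{L1}. It induces a homeomorphism of Berkovich spaces if the curves admit resolution of nonsingularities \cite{L2}, which is always the case by \cite{MT}. The curves were shown to be Galois conjugate when they are punctured Tate curves \cite{L2}, and when they have genus zero \cite{Ts}.

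We establish here the Hom-form with no Galois action. Set $C:=\mathbb C_p$ and $G:=\Gal(\Qb/\Q_p)$. Let $\mathrm{Dom}(S,X)$ be the set of dominant morphisms of $\Q_p$-schemes $S\to X$. Each of them lies over an element of $G$, hence induces an outer homomorphism $\Pi_S\to\Pi_X$. Let $\mathrm{OutHom}^{\mathrm{op}}(\Pi_S,\Pi_X)$ be the set of continuous open homomorphisms, modulo conjugation by $\Pi_X$.

\begin{theorem}[see Thm.~\ref{thm:main}]\label{thm:1}
Let $S$ be a smooth connected quasi-projective variety and $X$ a hyperbolic curve, both over $\Qb$. Then $f\mapsto f_*$ is a bijection
\[
\mathrm{Dom}(S,X)\longrightarrow\mathrm{OutHom}^{\mathrm{op}}(\Pi_S,\Pi_X).
\]
\end{theorem}

Thus $\Pi_S$ determines all the dominant morphisms from $S$ to hyperbolic curves. This may be viewed as a $p$-adic counterpart of the Siu--Beauville theorem on fibrations of K\"ahler manifolds. Isomorphisms are a special case, but the methods recalled above do not extend to homomorphisms. An open homomorphism only maps decomposition groups \emph{into} decomposition groups. A priori it may kill some of them and need not respect cusps, and it gives no homeomorphism.

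Our strategy loosely resembles that of Enriquez and Furusho \cite{EF}, although we use none of their statements. They identify $\mathsf{GRT}_1$ with the joint stabilizer of the outer classes of two strand doubling morphisms. An automorphism is only required to intertwine these morphisms up to an inner ambiguity, and the pentagon equation is forced by comparing the two constraints. Here the morphisms to be intertwined are the evaluations of Hodge--Tate forms. We show that an open homomorphism intertwines evaluation at a point $y$ of the target with evaluation at a point of the source, up to an unknown $\Q_p$-linear map. Doubling the point $y$ then forces this map to be a multiple of a field embedding.

To state the outcome, let $Y$ be a finite \'etale cover of $X$, with compactification $\bar Y$. A class $a\in H^1(\bar Y,\Q_p)$ has a Hodge--Tate form $\omega_a\in H^0(\bar Y_C,\Omega^1)$. Let $A_Y$ be the space of classes whose form is defined over $\Qb$. Let $R_Y\subset\mathrm{Sym}(A_Y)\otimes C$ be the ideal of polynomial relations between the forms $\omega_a$. For $\alpha:\Pi_S\to\Pi_X$, let $R_Y^\alpha$ be the ideal of relations between the forms $\omega_{\alpha^*a}$, viewed as functions on the tangent bundle of the corresponding cover of $S$.

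\begin{theorem}[see Thm.~\ref{thm:rel}]
If $\alpha$ is open, then there is $\sigma\in G$ such that $R^\alpha_Y=\sigma(R_Y)$ for all $Y$.
\end{theorem}

Thm.~\ref{thm:1} in turn computes stabilizers of outer morphisms, in the sense of \cite{EF}.

\begin{theorem}[see Cor.~\ref{cor:stab}]
Let $S,X$ be hyperbolic curves and let $f_1,\dots,f_r\in\mathrm{Dom}(S,X)$. The joint stabilizer of $f_{1*},\dots,f_{r*}$ in $\Out(\Pi_S)\times\Out(\Pi_X)$ is the group of pairs $(g,h)$ of $\Q_p$-automorphisms of $S$ and $X$ such that $hf_i=f_ig$ for all $i$.
\end{theorem}

Several ingredients come from earlier work. Recovering a curve from the relations between its Hodge--Tate forms is the method of \cite{M1}, and the role of compact subgroups goes back to \cite{M2}. The link between zeros of these forms and special fibers is due to Lepage: Lem.~\ref{lem:AS} and the disc case of Lem.~\ref{lem:local} are taken from \cite{L2,L3}. Lepage also used forms defined over a fixed local field, in the case of Mumford curves. Raynaud's ordinary covers were brought into anabelian geometry by Tamagawa, and ordinary parts of Jacobians also enter \cite{MT}. The differentiation in Prop.~\ref{prop:cone} is that of Terracini's lemma.

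The text has five sections. \S\ref{sec:1} contains background material. In \S\ref{sec:2}, we transfer zeros of forms along a homomorphism. In \S\ref{sec:3}, we construct many forms defined over one local field. These results are combined in \S\ref{sec:4} to give Thm.~\ref{thm:rel}, from which Thm.~\ref{thm:main} is derived in \S\ref{sec:5}.

Throughout, a \emph{variety} is smooth, connected and quasi-projective over $\Qb$, and a \emph{cover} is connected and finite \'etale. The letter $\ell$ denotes a prime $\neq p$, and $|p|=1/p$. We write $a_n\ll b_n$ if $a_n\le Mb_n$ for some $M$ independent of $n$.

\section{Tempered fundamental groups and Hodge--Tate forms}\label{sec:1}

We recall the tempered group and its decomposition groups (\S\ref{sec:11}), then the Hodge--Tate map (\S\ref{sec:12}). The latter is made explicit on discs and annuli in \S\ref{sec:13}. For skeleta of Berkovich curves, we refer to \cite{BPR}.

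\subsection{Tempered groups and decomposition groups}\label{sec:11}

Let $S$ be a variety and $S^\an$ the Berkovich space of $S_C$. The following facts can be found in \cite{An}, \S4. The group $\Pi_S$ is complete and metrizable, and its profinite completion $\hat\Pi_S$ is the \'etale fundamental group. For a cover $T$ of $S$, set $N_T:=\ker(\Pi_T\to\pi_1^{\mathrm{top}}(T^\an))$. If $T$ is Galois, then $\Delta_T:=\Pi_S/N_T$ is a finitely generated discrete group, and $\Pi_S=\varprojlim\Delta_T$. For a curve, $\Delta_T$ is virtually free and $\Pi_S$ injects into $\hat\Pi_S$.

We view $H^1(S,\Z_\ell)$ and $H^1(S,\Z_p)$ as groups of continuous characters of $\Pi_S$. A class is called \emph{topological} if it vanishes on $N_S$.

Let $X$ be a curve. The points of $\bar X\smallsetminus X$ are its cusps. We denote by $b(X)$ the first Betti number of $\bar X^\an$, which is that of the dual graph of any semistable model. The \emph{decomposition groups} of $x\in\bar X^\an$ are the stabilizers in $\hat\Pi_X$ of the points above $x$ in $\varprojlim\bar Y^\an$, where $Y$ runs over the Galois covers of $X$. They form a conjugacy class, and $D_x$ denotes any of them. A class is \emph{trivial at $x$} if it vanishes on $D_x$. For $c\in H^1(X,\Z_p)$, set
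\[
\|c\|_x:=\max_{\gamma\in D_x}|c(\gamma)|.
\]
The \emph{genus} of a point of type 2 is that of its residue curve.

\begin{lemma}\label{lem:dec}
(a) Any decomposition group is conjugate to a compact subgroup of $\Pi_X$. Any compact subgroup of $\Pi_X$ is contained in a decomposition group.

(b) The image of $N_X$ in $\Delta_Y$ is generated by finite subgroups. A class is topological if and only if it is trivial at all points of $X^\an$.

(c) If $x$ has positive genus, then some $\chi\in H^1(\bar X,\Z_\ell)$ is nontrivial at $x$ and only there.

(d) Let $\chi\in H^1(\bar X,\Z_\ell)$. It is trivial at the points of type 1 or 4, and on open discs. On an open annulus, it is either trivial, or nontrivial exactly along the skeleton.
\end{lemma}

\begin{proof}
The group $\Delta_Y$ acts on the universal topological cover of $\bar Y^\an$, which retracts equivariantly onto a tree.

(a) The stabilizer of a point for this action is finite, and maps isomorphically onto the stabilizer of its image in $\Gal(Y/X)$. Passing to the limit gives the first statement. A compact subgroup has finite image in $\Delta_Y$, so it fixes a point of the tree. Its fixed loci in the spaces $\bar Y^\an$ then form a projective system of nonempty compact sets, whose limit is nonempty.

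(b) The quotient of $\Delta_Y$ by the subgroup generated by the stabilizers of the points of the tree is the fundamental group of the orbit space, namely $\pi_1^{\mathrm{top}}(X^\an)$.

(c) Choose a class on the special fiber of a semistable model which is nonzero on the normalization of the component of $x$, and zero on the other normalized components. Lift it to the model.

(d) The absolute Galois group of $\mathcal H(x)$ is pro-$p$ if $x$ has type 1 or 4. By Kummer theory, $\chi$ vanishes on a closed disc, and on a closed annulus it is a multiple of the class of the coordinate.
\end{proof}

\subsection{Hodge--Tate forms}\label{sec:12}

Fix an isomorphism $\Z_p\simeq\Z_p(1)$, and let $\kappa(u)$ be the Kummer class of an invertible function $u$. For any smooth $C$-analytic space $U$, there is a $\Z_p$-linear map
\[
H^1(U,\Z_p(1))\to H^0(U,\Omega^1),\qquad c\mapsto\omega_c,
\]
such that $\omega_{\kappa(u)}=du/u$ (\cite{Sc}, Lem.~3.24). It is functorial in $U$ and compatible with the action of $G$. If $U$ comes from a proper curve over $\Qb$, then the forms $\omega_c$ span $H^0(U,\Omega^1)$ over $C$. This is part of the Hodge--Tate decomposition (\cite{Sc}, Thm.~3.20 and Rem.~3.21).

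Let $T$ be a variety and $c\in H^1(T,\Z_p)$. Choose a normal crossing compactification, with boundary given Zariski locally by $t_1\cdots t_r=0$. By purity, $c-\sum m_i\kappa(t_i)$ extends across the boundary for suitable $m_i\in\Z_p$. Hence $\omega_c$ has logarithmic poles, with residues $m_i$, and it is algebraic over $C$.

When $T$ is a curve and $c$ is given, $T_n$ denotes the cover attached to the kernel of $c$ modulo $p^n$.

\subsection{Auxiliary results on discs and annuli}\label{sec:13}

Given a coordinate $t$ and $r>0$, let $\eta(a,r)$ be the point defined by the sup norm on $\{|t-a|\le r\}$.

\begin{lemma}\label{lem:local}
Let $T$ be a curve and $c\in H^1(T,\Z_p)$. Let $U\subset T^\an$ be an open disc, an open annulus or a punctured open disc, with coordinate $t$.

(a) There are $m\in\Z_p$, with $m=0$ for a disc, and a function $u$ on $U$ with $|u|=1$, such that $c=m\kappa(t)+\kappa(u)$ on every closed subdisc or subannulus. One may prescribe $u(t_0)=1$ at a given $C$-point. One has $\omega_c=m\,dt/t+du/u$.

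(b) If $s=\eta(a,r)\in U$, then $\|c\|_s\ge r\,|\omega_c/dt|_s$.

(c) Let $U$ be a disc. If $|u-1|\le\delta$ on a subdisc $U'$, then $\|c\|_s\le p^3\delta$ on $U'$. If moreover $\delta\le|p|^{n+2}$, then $T_n$ splits over $U'$.

(d) Let $U$ be a disc. If $u$ is injective on an open subdisc $U'$, then any point of $T_n^\an$ above $U'$ lies in an open disc.
\end{lemma}

\begin{proof}
(a) A closed subdisc or subannulus $B\ni t_0$ has trivial Picard group. So on $B$, the class $c$ modulo $p^n$ is that of $t^{m_n}u_n$, where $|u_n|=1$ and $u_n(t_0)=1$. One has $m_{n+1}\equiv m_n$ modulo $p^n$ and $u_{n+1}=u_nv_n^{p^n}$, with $v_n$ normalized in the same way. On a strictly smaller $B'\ni t_0$, one has $|v_n-1|\le\rho$ for some $\rho<1$ independent of $n$. Hence $u_n$ converges on $B'$ to some $u$, and
\[
u/u_n=\Big(\prod_{k\ge n}v_k^{p^{k-n}}\Big)^{p^n}.
\]
This gives the formula on $B'$, with $m=\lim m_n$. As $u$ is determined by $\omega_c$ and $u(t_0)=1$, the functions so obtained glue.

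(b) Assume $\|c\|_s\le|p|^n$. Then $t^{m'}u=g^{p^n}$ in $\mathcal H(s)$, for an integer $m'\equiv m$ modulo $p^n$. The derivation $d/dt$ of $\mathcal H(s)$ has norm at most $1/r$. Therefore $|m'/t+u^{-1}du/dt|_s\le|p|^n/r$. Since $|t|_s\ge r$, one may replace $m'$ by $m$.

(c) The binomial series gives a $p^n$-th root of $u$ when $|u-1|\le|p|^{n+2}$.

(d) The function $u$ identifies $U'$ with an open disc in $\mathbb G_m$. The preimage of such a disc under $w\mapsto w^{p^n}$ is a disjoint union of open discs.
\end{proof}

\section{Transfer of zeros along a homomorphism}\label{sec:2}

The goal of this section is Prop.~\ref{prop:zeros}. We first isolate the property of open homomorphisms which will be used (\S\ref{sec:21}). We then locate the $\ell$-adic classes of the covers $T_n$ (\S\ref{sec:22}), and compare source and target in \S\ref{sec:23}.

\subsection{Non-degenerate homomorphisms}\label{sec:21}

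Let $S$ be a variety, $X$ a hyperbolic curve and $\alpha:\Pi_S\to\Pi_X$ a continuous homomorphism. To a cover $Y$ of $X$ corresponds the cover $T$ of $S$ with $\Pi_T=\alpha^{-1}(\Pi_Y)$.

\begin{definition}
The homomorphism $\alpha$ is \emph{non-degenerate} if, for every $Y$ and every $\ell$, the map $\alpha^*:H^1(Y,\Z_\ell)\to H^1(T,\Z_\ell)$ takes non-topological classes to non-topological classes.
\end{definition}

This property is inherited by the restrictions $\Pi_T\to\Pi_Y$.

\begin{lemma}\label{lem:nd}
(a) An open homomorphism is non-degenerate.

(b) Let $\alpha$ be non-degenerate, and let $S_0\subset S$ be a curve such that $\hat\Pi_{S_0}\to\hat\Pi_S$ is surjective. Then the composite $\Pi_{S_0}\to\Pi_X$ is non-degenerate.
\end{lemma}

\begin{proof}
(a) If $\alpha^*\chi$ is topological, then $\chi$ vanishes on the open subgroup $\alpha(N_T)$. Its image on any compact subgroup is then finite, hence zero. By Lem.~\ref{lem:dec}(a) and (b), $\chi$ is topological.

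(b) By Berkovich's theorem \cite{Be}, a class of $H^1(T,\Q_\ell)$ is topological if and only if it is fixed by an open subgroup of the Galois group of a local field of definition. The preimage $T_0$ of $S_0$ in $T$ is connected, and $H^1(T,\Q_\ell)\to H^1(T_0,\Q_\ell)$ is injective and equivariant. So a class whose restriction is topological is itself topological.
\end{proof}

\subsection{Auxiliary results on cyclic covers}\label{sec:22}

\begin{lemma}[see \cite{L2}]\label{lem:AS}
Let $Y$ be a curve, $c\in H^1(Y,\Z_p)$ and $y\in Y(C)$. Assume that $e:=1+\ord_y\omega_c$ is finite, at least $2$ and prime to $p$. Set $\rho_n:=|p^n(\zeta_p-1)|^{1/e}$. For a suitable coordinate $t$ at $y$ and for $n$ large, the point $x_n:=\eta(0,\rho_n)$ lies below a point of positive genus of $Y_n^\an$.
\end{lemma}

\begin{proof}
Choose $t$ so that $u=1+t^e$ in Lem.~\ref{lem:local}(a). Near $y$, the torsor defined by $c$ modulo $p^n$, which is a union of copies of $Y_n$, has equation $w^{p^n}=1+t^e$. Set $w=1+(\zeta_p-1)v$. The polynomial $w^{p^n}-1$ has exactly $p$ roots with $|v|\le1$, and their residues are the elements of $\mathbb F_p$. It is therefore equal to $p^n(1-\zeta_p)Q_n(v)$, where $Q_n$ is integral with reduction $v^p-v$. After rescaling $t$, the affinoid $|v|\le1$ has reduction $t^e=v^p-v$. This curve has genus $(e-1)(p-1)/2>0$, and the Shilov point of the affinoid lies above $x_n$.
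\end{proof}

\begin{lemma}\label{lem:source}
Let $T$ be a curve and $c\in H^1(T,\Z_p)$.

(a) Assume $\omega_c=0$. There is a finite set $F\subset\bar T^\an$ such that, for all $n$, any non-topological class of $H^1(\bar T_n,\Z_\ell)$ is nontrivial at some point above $F$.

(b) Assume $\omega_c\ne0$. For infinitely many $n$, let $s_n\in T^\an$ lie below a point at which some class of $H^1(\bar T_n,\Z_\ell)$ is nontrivial. Assume that $\|c\|_{s_n}\to0$. Then there is a zero $z\in\bar T(C)$ of $\omega_c$ such that, along a subsequence, every $d\in H^1(T,\Z_p)$ with $\omega_d\neq0$ satisfies
\[
\|d\|_{s_n}\gg|p|^{nk/e},\qquad e:=1+\ord_z\omega_c,\quad k:=1+\ord_z\omega_d .
\]
\end{lemma}

\begin{proof}
Let $P$ be the set of poles of $\omega_c$. By \S\ref{sec:12}, $c$ extends to $\bar T\smallsetminus P$.

(a) Here $P$ is empty. A semistable model decomposes $\bar T^\an$ into finitely many vertices, finitely many open annuli, and open discs. By Lem.~\ref{lem:local}(a), $\bar T_n$ splits over these annuli and discs. By Lem.~\ref{lem:dec}(d), one may take for $F$ the vertices, together with one point on the skeleton of each annulus.

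(b) By Lem.~\ref{lem:dec}(d) and Lem.~\ref{lem:local}(c) and (d), $s_n$ has type 2 or 3, and
\begin{equation}\label{eq:nodisc}
\text{$s_n$ lies in no open disc on which $u$ is injective or $|u-1|\le|p|^{n+2}$.}
\end{equation}
Choose a semistable model $\mathcal T$ of $\bar T$ on which the zeros and poles of $\omega_c$ specialize to distinct smooth points. We also require that on the residue disc $U_z$ of each zero $z$, one has $u=1+t^e$ for some coordinate $t$. Let $\Gamma$ be the skeleton of $\mathcal T$, together with the rays leading to $P$. Its complement is a disjoint union of open discs.

The line bundle $\omega_{\mathcal T}(P)$ defines a continuous metric on $\Omega^1(P)$. On the compact set $\bar T^\an\smallsetminus\bigcup U_z$, the norm of $\omega_c$ is bounded below by some $\varepsilon>0$. Let $U$ be a component of the complement of $\Gamma$ other than the $U_z$. Identify it with the open unit disc, with any $C$-point as origin. Then
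\[
u=1+a_1t+a_2t^2+\cdots,\qquad |a_i|\le1,\quad |a_1|\ge\varepsilon .
\]
So $u$ is injective on $|t|<\varepsilon$, and $\|c\|_{\eta(0,r)}\ge\varepsilon r$ by Lem.~\ref{lem:local}(b). By \eqref{eq:nodisc}, $s_n\in U$ implies $\|c\|_{s_n}\ge\varepsilon^2$. Next, the locus where a finite cover splits is open, and any neighborhood of a point of $\Gamma\smallsetminus P$ contains such a disc $U$. Hence $\|c\|_s\ge\varepsilon$ on $\Gamma\smallsetminus P$. As $\|c\|_{s_n}\to0$, a subsequence of $(s_n)$ lies in one $U_z$.

Write $s_n=\eta(a_n,r_n)$ in $U_z$. Any root of unity $\zeta\ne1$ satisfies $|\zeta-1|\ge|p|$, so $t^e$ is injective on $|t-a_n|<|pa_n|$. Then \eqref{eq:nodisc} gives $r_n\ge|pa_n|$ and
\[
r_n\le|t|_{s_n}\le p\,r_n,\qquad |t|_{s_n}^e\ge|p|^{n+2}.
\]
Lem.~\ref{lem:local}(b) yields $\|c\|_{s_n}\gg|t|_{s_n}^e$, so $|t|_{s_n}\to0$. Applying the same lemma to $d$ on a small punctured disc around $z$, one obtains
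\[
\|d\|_{s_n}\gg r_n|t|_{s_n}^{k-1}\gg|t|_{s_n}^k\gg|p|^{nk/e}.\qedhere
\]
\end{proof}

\subsection{Comparison of source and target}\label{sec:23}

\begin{proposition}\label{prop:zeros}
Let $T$ be a curve, $Y$ a hyperbolic curve and $\beta:\Pi_T\to\Pi_Y$ a non-degenerate homomorphism. Write $d^*:=\beta^*d$. Let $c\in H^1(\bar Y,\Q_p)$ and $y\in Y(C)$ be such that $e:=1+\ord_y\omega_c$ belongs to $\{2,3\}$ and is prime to $p$. Then $\omega_{c^*}\ne0$, and there is $z\in\bar T(C)$ such that for all $d\in H^1(\bar Y,\Q_p)$:

(a) $\ord_y\omega_d\ge1$ implies $\ord_z\omega_{d^*}\ge1$;

(b) $\ord_y\omega_d\ge3$ implies $\ord_z\omega_{d^*}>\ord_z\omega_{c^*}$.
\end{proposition}

\begin{proof}
We may assume that the classes are integral. Let $Y_n$ and $T_n$ be the covers defined by $c$ and $c^*$, so that $\Pi_{T_n}=\beta^{-1}(\Pi_{Y_n})$. Let $x_n$ be as in Lem.~\ref{lem:AS}. By Lem.~\ref{lem:dec}(c), there is $\chi_n\in H^1(\bar Y_n,\Z_\ell)$ which is nontrivial at exactly one point, and this point lies above $x_n$. By non-degeneracy, $\chi_n^*$ is not topological.

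Let $s\in\bar T^\an$, and assume that $\chi_n^*$ is nontrivial at a point above $s$. By Lem.~\ref{lem:dec}(a), $\hat\beta(D_s)$ is contained in the decomposition group $D_x$ of some $x\in\bar Y^\an$. The class $\chi_n$ is then nontrivial at a point above $x$, so $x=x_n$. Thus
\begin{equation}\label{eq:incl}
1\ne\hat\beta(D_s)\subset D_{x_n}\quad\text{up to conjugation.}
\end{equation}
Any cover of $Y$ splits near $y$. So any open normal subgroup of $\hat\Pi_Y$ contains $D_{x_n}$ for $n$ large. It follows that a given $s$ satisfies \eqref{eq:incl} for finitely many $n$ only.

Applying this to the cusps of $T$, we find that $\chi_n^*\in H^1(\bar T_n,\Z_\ell)$ for $n$ large. If $\omega_{c^*}$ were zero, applying it to the points of the set $F$ would contradict Lem.~\ref{lem:source}(a). Hence $\omega_{c^*}\ne0$.

Choose $s_n\in T^\an$ below a point where $\chi_n^*$ is nontrivial. Let $k$ be an integer with $1\le k\le1+\ord_y\omega_d$. The function $u$ attached to $d$ near $y$ is $1+O(t^k)$. So \eqref{eq:incl} and Lem.~\ref{lem:local}(c) give
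\[
\|d^*\|_{s_n}\le\|d\|_{x_n}\ll\rho_n^k\ll|p|^{nk/e}.
\]
In particular $\|c^*\|_{s_n}\to0$. Let $z$ be the zero of $\omega_{c^*}$ provided by Lem.~\ref{lem:source}(b). Set $e^*:=1+\ord_z\omega_{c^*}\ge2$ and $k^*:=1+\ord_z\omega_{d^*}$. Comparing the lower and upper bounds for $\|d^*\|_{s_n}$, we get
\[
k^*/e^*\ge k/e ,
\]
which also holds if $\omega_{d^*}=0$. For $k=2$ this gives $k^*\ge4/3$, whence (a). For $k=4$ it gives $k^*>e^*$, whence (b).
\end{proof}

\section{Hodge--Tate forms defined over a local field}\label{sec:3}

To apply Prop.~\ref{prop:zeros}, one needs many forms vanishing at a given point. We obtain them from ordinary Prym varieties (\S\ref{sec:31}) and study their jets (\S\ref{sec:32}). In \S\ref{sec:33}, we show that they generate all function fields. In this section, $X$ is a hyperbolic curve.

\subsection{Ordinary covers}\label{sec:31}

Let $Y$ be a cover of $X$ such that $\bar Y$ has genus $\ge2$. Let $\mathcal Y$ be the stable model of $\bar Y$, with special fiber $\mathcal Y_s$. Let $\nu$ be the number of normalized components of $\mathcal Y_s$ of positive genus. A nonzero $\psi\in H^1(\mathcal Y_s,\Z/\ell)$ defines a cyclic \'etale cover of $\mathcal Y$, hence a cover $Z$ of $Y$. The \emph{new part} of a Jacobian, or of a space of classes or of forms, is the part on which the norm element of this cyclic group vanishes.

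Call $\psi$ \emph{ordinary} if, on each of the $\nu$ components, it defines a connected cover whose Jacobian has ordinary new part. By Raynaud's theorem (\cite{R}, Thm.~4.3.1), a smooth proper curve of genus $\ge2$ over $\overline{\mathbb F}_p$ has such a cover for every sufficiently large $\ell$. In genus 1, the new part is zero. As the restrictions of $\psi$ to the normalized components can be prescribed, ordinary characters exist for all large $\ell$. For such a character, counting vertices and edges gives
\begin{equation}\label{eq:betti}
b(Z)-b(Y)=(\ell-1)\big(b(Y)-1+\nu\big).
\end{equation}

Call a cover $Y$ of $X$ \emph{large} if it is Galois and $b(Y)\ge2$.

\begin{lemma}
Every cover of $X$ is dominated by a large one.
\end{lemma}

\begin{proof}
The number $b(Y)$ is the toric rank of the Jacobian, so it does not decrease in covers. We may assume that $\bar Y$ has genus $g\ge2$. If $\bar Y$ does not have good reduction, then $b(Y)+\nu\ge2$, and \eqref{eq:betti} gives the result.

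If $\bar Y$ has good reduction, then its maximal abelian \'etale cover of exponent $p$ does not. Indeed, the group $(\Z/p)^{2g}$ would otherwise act faithfully on the smooth special fiber of this cover \cite{DM}, with quotient $\mathcal Y_s$. The action would be free by the Hurwitz formula. This is impossible, since $\mathcal Y_s$ has $p$-rank at most $g$.
\end{proof}

\begin{lemma}\label{lem:prym}
Let $\psi$ be ordinary. Let $K/\Q_p$ be a finite extension over which $\mathcal Y$, the cover defined by $\psi$ and its group are defined. Assume that the Galois group $G_K$ acts trivially on the dual graph of this cover. Then the new part of $H^1(\bar Z,\Q_p)$ contains $a:=b(Z)-b(Y)$ classes whose forms are defined over $K$ and linearly independent over $C$.
\end{lemma}

\begin{proof}
Let $P$ be the new part of the Jacobian of $\bar Z$. The new part of $H^1(\bar Z,\Q_p(1))$ is $V:=V_pP$. The reduction of $P$ is an extension of an ordinary abelian variety by a split torus of rank $a$. By Raynaud uniformization \cite{BL}, $V$ has a $G_K$-stable filtration whose graded pieces are, in this order,
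\[
\Q_p(1)^a,\qquad U'(1),\qquad U,\qquad \Q_p^a .
\]
Here $U$ and $U'$ are unramified, of dimension $\dim P-a$. By the Weil bounds, $1$ is not an eigenvalue of Frobenius on $U$.

Let $V^0$ be formed by the first two pieces, and set $W:=V/V^0$. By Tate's theorem \cite{Ta}, inertia acts on no nonzero element of $C$ through the cyclotomic character. So the equivariant map $c\mapsto\omega_c$ kills $V^0$. By \S\ref{sec:12}, the induced map
\[
W\otimes C\to H^0(\bar Z_K,\Omega^1)^{\mathrm{new}}\otimes_KC
\]
is surjective. Both sides have dimension $\dim P$, so it is bijective. By Sen's theorem \cite{Sen}, inertia then acts on $W$ through a finite quotient. As this action is unipotent, it is trivial. Considering the eigenvalues of Frobenius, one finds $\dim W^{G_K}=a$. The forms attached to $W^{G_K}$ are $G_K$-invariant, hence defined over $K$.
\end{proof}

\subsection{Jets}\label{sec:32}

Recall that $A_Y\subset H^1(\bar Y,\Q_p)$ is the space of classes whose form is defined over $\Qb$.

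Consider the following data: a finite Galois extension $K/\Q_p$; a cover $Z$ of $X$, with a model $Z_K$ having a rational point; and a subspace $E\subset H^1(\bar Z,\Q_p)$ whose forms are defined over $K$. For $\tau\in\Gal(K/\Q_p)$, set $Z^\tau:=Z_K\otimes_{K,\tau}C$. Set
\[
\mathbf Z:=\prod_\tau Z^\tau,\qquad E^\vee:=\mathrm{Hom}_{\Q_p}(E,C).
\]
For $\mathbf y=(y_\tau)\in\mathbf Z$, let $\Lambda^k(\mathbf y)\subset E^\vee$ be the $C$-span of the maps taking $a\in E$ to one of the first $k$ Taylor coefficients of $\tau(\omega_a)$ at $y_\tau$, for the various $\tau$.

\begin{lemma}\label{lem:jets}
Let $Y$ be a large cover. One can choose these data so that $Z$ dominates $Y$, $E$ contains $A_Y$, and
\begin{equation}\label{eq:indep}
\dim\big(\Lambda^3(\mathbf y)+\Lambda^3(\mathbf y')\big)=6\,[K:\Q_p]\quad\text{for general }(\mathbf y,\mathbf y')\in\mathbf Z^2.
\end{equation}
\end{lemma}

\begin{proof}
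Choose an ordinary character of $Y$, with cover $Z^{(0)}$. Let $K$ be Galois and as in Lem.~\ref{lem:prym}. Enlarge it so that the forms of $A_Y$ are defined over $K$, and so that $Z^{(0)}$ has a $K$-point with smooth reduction.

A surjection from the fundamental group of the dual graph of $\mathcal Y$ to $\Z$ defines a tower of topological covers $Y^{(j)}$ of $Y$, of degrees $p^j$. Set $Z^{(j)}:=Z^{(0)}\times_YY^{(j)}$. The special fibers of these curves are obtained by gluing copies of the normalized components of those of $Y$ and $Z^{(0)}$. Hence the tower is defined over the same field $K$, Galois acts trivially on its dual graphs, and the rational point lifts.

The cover $Z^{(j)}\to Y^{(j)}$ is again defined by an ordinary character. By \eqref{eq:betti}, $b(Z^{(j)})-b(Y^{(j)})\ge p^j$. Let $E_j$ be the space of classes on $\bar Z^{(j)}$ whose form is defined over $K$, and set $E_\infty:=\bigcup E_j$. By Lem.~\ref{lem:prym}, for each $\tau$ the map $a\mapsto\tau(\omega_a)$ has infinite rank on $E_\infty\otimes C$.

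We now choose the $2[K:\Q_p]$ points one at a time, each in the appropriate tower $(Z^{(j),\tau})_j$. The jets at the points already chosen vanish on a subspace of finite codimension of $E_\infty\otimes C$. This subspace gives three linearly independent forms on some $Z^{(j),\tau}$. Their Wronskian is nonzero at a general point, which we lift to the tower and take as the next point.

In the end, the $6[K:\Q_p]$ Taylor coefficients are independent on $E_\infty\otimes C$, hence on $E_j\otimes C$ for some $j$. Independence is an open condition, so we may take $Z:=Z^{(j)}$ and $E:=E_j$.
\end{proof}

Let $\mathbf U\subset\mathbf Z$ be the dense open set on which $\dim\Lambda^3(\mathbf y)=3[K:\Q_p]$. We view $y\in Z_K(K)$ as the point $(\tau y)_\tau$ of $\mathbf Z$. These points are Zariski dense, being the $\Q_p$-points of the Weil restriction of $Z_K$, which is smooth and has a rational point. For such a point,
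\begin{equation}\label{eq:ann}
\Lambda^k(y)\ \text{is the annihilator of}\ \{a\in E:\ord_y\omega_a\ge k\}.
\end{equation}
If moreover $y\in\mathbf U$, then the map $E\to K^3$ given by the first three Taylor coefficients at $y$ is surjective, as it becomes so after tensoring with $C$. In particular,
\begin{equation}\label{eq:exists}
\text{for $y\in Z_K(K)\cap\mathbf U$ and $e\in\{2,3\}$, some $c\in E$ has $\ord_y\omega_c=e-1$.}
\end{equation}

\subsection{Generation of function fields}\label{sec:33}

Let $L_X$ be the union of the function fields $C(Y)$ of the covers of $X$. It is a Galois extension of $C(X)$ with group $\hat\Pi_X$. Set $A:=\bigcup A_Y$.

\begin{proposition}\label{prop:gen}
The field $L_X$ is generated over $C$ by the ratios $\omega_a/\omega_b$, where $a,b\in A$ and $\omega_b\ne0$.
\end{proposition}

\begin{proof}
Let $F$ be the subfield generated by these ratios. It is stable under $\hat\Pi_X$. Let $N$ be the kernel of the action on $F$.

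We first show that $N=1$. An element of $N$ multiplies all the $\omega_a$ by one and the same function. That function is constant, since it preserves a nonzero finite-dimensional space of forms. So the subgroup $N_0$ fixing all the $\omega_a$ is open in $N$, and it is normal in $\hat\Pi_X$. As $\hat\Pi_X$ is torsion-free, it suffices to prove $N_0=1$.

Let $Y$ be large, and let $\psi$ be an ordinary character of $Y$, with $\ell$ odd. By Lem.~\ref{lem:prym}, the corresponding cover carries a nonzero new form $\omega_a$ with $a\in A$. No generator of the cyclic group fixes this form, so $\psi$ vanishes on $N_0\cap\hat\Pi_Y$.

Let $x\in Y^\an$ have positive genus. Write $\psi=\psi_x+\psi'$, where $\psi'$ is trivial at $x$ and $\psi_x$ is nontrivial at $x$ only. Then $-\psi_x+\psi'$ is also ordinary. Hence $\psi_x$ vanishes on $N_0\cap\hat\Pi_Y$, and in particular on the commutators of $N_0$ with $\hat\Pi_Y$. So $N_0$ fixes $\psi_x$, and therefore fixes $x$. This holds for every point of positive genus of every large cover.

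By \eqref{eq:exists} and Lem.~\ref{lem:AS}, some $y\in Y(C)$ is a limit of images of such points. Thus $N_0$ fixes $y$. As $\Gal(Y/X)$ acts freely on $Y(C)$, we get $N_0\subset\hat\Pi_Y$. Since $Y$ is arbitrary, $N_0=1$.

For $Y$ large, $F$ is therefore Galois over $F\cap C(Y)$, with group $\hat\Pi_Y$. Let $W$ be the smooth proper curve with function field $F\cap C(Y)$, and let $\delta$ be the degree of $\bar Y\to W$. Every cyclic \'etale cover of $\bar Y$ of degree $\ell$ is the normalized pull-back of a cyclic cover of $W$. If $\ell>\delta$, the latter is unramified. So $H^1(W,\Z/\ell)\to H^1(\bar Y,\Z/\ell)$ is surjective, and $g(W)\ge g(\bar Y)\ge2$. The Hurwitz formula gives $\delta=1$, that is, $C(Y)\subset F$.
\end{proof}

\section{Characterization of relations via the doubling of a point}\label{sec:4}

This section contains the proof of Thm.~\ref{thm:rel}. We treat a source of dimension one in \S\ref{sec:41}, and the general case in \S\ref{sec:42}.

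\subsection{The case of a curve}\label{sec:41}

Let $(K,Z,E)$ be as in Lem.~\ref{lem:jets}. A tangent vector $v$ to $Z^\tau$ defines the element $a\mapsto\tau(\omega_a)(v)$ of $E^\vee$. Let $\mathcal C_\tau$ be the Zariski closure of the set of these elements. By \eqref{eq:indep}, it is an irreducible cone of dimension 2.

Similarly, let $T$ be a variety and $\beta:\Pi_T\to\Pi_Z$ a continuous homomorphism. Let $\mathcal C(\beta)$ be the closure of the set of elements $a\mapsto\omega_{\beta^*a}(v)$, where $v$ is tangent to $T_C$. It is an irreducible cone.

\begin{proposition}\label{prop:cone}
If $T$ is a curve and $\beta$ is non-degenerate, then $\mathcal C(\beta)=\mathcal C_\tau$ for some $\tau$.
\end{proposition}

\begin{proof}
By \eqref{eq:exists}, Prop.~\ref{prop:zeros} applies at each $y\in Z_K(K)\cap\mathbf U$, with some $c\in E$. Let $z(y)$ be the resulting point of $\bar T(C)$. In particular, the forms $\omega_{\beta^*a}$, $a\in E$, are not all zero. They define a morphism $\iota$ from $\bar T_C$ to the space of lines of $E^\vee$. Explicitly, let $m(z)$ be the least order of these forms at $z$. Then $\iota(z)$ is spanned by the map taking $a$ to the coefficient of order $m(z)$ of $\omega_{\beta^*a}$. The set $B:=\{z:m(z)\ne0\}$ is finite.

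By Prop.~\ref{prop:zeros} and \eqref{eq:ann}, one has
\[
\iota(z(y))\subset\Lambda^3(y)\ \text{ always},\qquad \iota(z(y))\subset\Lambda^1(y)\ \text{ if }z(y)\notin B .
\]
For a fixed $z$, the condition $\iota(z)\subset\Lambda^3(\mathbf y)$ defines a closed subset of $\mathbf U$. This subset is not all of $\mathbf U$, because $\Lambda^3(\mathbf y)\cap\Lambda^3(\mathbf y')=0$ for a general pair, by \eqref{eq:indep}. Hence $z(y)\notin B$ for a Zariski dense set of points $y$. It follows that the closed set
\[
I:=\{(\mathbf y,z)\in\mathbf U\times\bar T_C:\ \iota(z)\subset\Lambda^1(\mathbf y)\}
\]
has an irreducible component $I_0$ which dominates $\mathbf U$.

Near a general point of $I_0$, choose local coordinates, still denoted $y_\tau$ and $z$. Let $v_\tau(y_\tau)\in E^\vee$ be the evaluation at $y_\tau$, and let $v(z)$ be a local generator of $\iota(z)$. On $I_0$, one has
\begin{equation}\label{eq:first}
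v(z)=\sum_\tau\lambda_\tau\,v_\tau(y_\tau)
\end{equation}
for some regular functions $\lambda_\tau$, not all zero. We now double the points $y_\tau$, that is, we differentiate:
\[
v'(z)\,dz=\sum_\tau v_\tau(y_\tau)\,d\lambda_\tau+\sum_\tau v_\tau'(y_\tau)\,\lambda_\tau\,dy_\tau .
\]
The vectors $v_\tau(y_\tau)$ and $v'_\tau(y_\tau)$, taken for all $\tau$, are linearly independent, since $\mathbf y\in\mathbf U$. So each form $\lambda_\tau\,dy_\tau$ is a multiple of $dz$. On the other hand, the $dy_\tau$ are linearly independent on $I_0$, since $I_0$ dominates $\mathbf U$. Therefore exactly one $\lambda_\tau$ is nonzero.

For this $\tau$, \eqref{eq:first} shows that $\mathcal C_\tau\subset\mathcal C(\beta)$. As $\mathcal C(\beta)$ is irreducible of dimension at most 2, equality holds.
\end{proof}

\subsection{The general case}\label{sec:42}

The ideals $R_Y$ and $R_Y^\alpha$ of $\mathrm{Sym}(A_Y)\otimes C$ are those defined in the Introduction. The group $G$ acts on this algebra through $C$.

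\begin{theorem}\label{thm:rel}
Let $S$ be a variety, $X$ a hyperbolic curve and $\alpha:\Pi_S\to\Pi_X$ a non-degenerate homomorphism, for instance an open one. There is $\sigma\in G$ such that $R_Y^\alpha=\sigma(R_Y)$ for every cover $Y$ of $X$.
\end{theorem}

\begin{proof}
Let $Y$ be large, and let $(K,Z,E)$ be as in Lem.~\ref{lem:jets}. Let $\beta:\Pi_T\to\Pi_Z$ be the restriction of $\alpha$, where $T$ corresponds to $Z$.

Fix a projective embedding of $T$. By the Lefschetz theorem for quasi-projective varieties (\cite{GM}, Part~II, \S5.1), a general linear section $T_0$ of dimension one is a smooth connected curve such that $\hat\Pi_{T_0}\to\hat\Pi_T$ is surjective. By Lem.~\ref{lem:nd}(b) and Prop.~\ref{prop:cone}, the cone attached to $T_0$ is one of the $\mathcal C_\tau$. The vectors tangent to such curves are Zariski dense in the tangent bundle of $T$. So $\mathcal C(\beta)$ is contained in $\bigcup_\tau\mathcal C_\tau$, and it contains one of these cones. Being irreducible, it is equal to some $\mathcal C_\tau$.

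If $\sigma\in G$ extends $\tau$, then $\mathcal C_\tau=\sigma(\mathcal C_{\mathrm{id}})$. Intersecting the ideals of these cones with $\mathrm{Sym}(A_Y)\otimes C$, we get $R_Y^\alpha=\sigma(R_Y)$.

The set of $\sigma$ satisfying this equality is thus nonempty. It is closed in $G$, since $R_Y$ is defined over $K$, and it decreases as $Y$ grows. By compactness, some $\sigma$ satisfies the equality for all large $Y$, hence for all $Y$.
\end{proof}

\section{Open homomorphisms and their stabilizers}\label{sec:5}

We check in \S\ref{sec:51} that the map of Thm.~\ref{thm:1} is well defined. Its bijectivity is proved in \S\ref{sec:52}, and stabilizers are computed in \S\ref{sec:53}.

\subsection{An auxiliary result}\label{sec:51}

\begin{lemma}\label{lem:open}
If $f\in\mathrm{Dom}(S,X)$, then $f_*$ is open and its image has finite index.
\end{lemma}

\begin{proof}
Twisting $X$ by an element of $G$, we may assume that $f$ is a $\Qb$-morphism. The groups $N_T$, for $T$ a Galois cover of $S$, form a basis of neighborhoods of $1$ in $\Pi_S$. As the groups are complete and metrizable, $f_*$ is open as soon as the closure of each $f_*(N_T)$ is open.

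Choose a curve $T_0$ with a morphism to $T$, such that $T_0\to X$ is a Galois cover of a Zariski open set $U\subset X$. Let $m$ be its degree. It suffices to show that the closure $M$ of the image of $N_{T_0}$ in $\Pi_X$ is open. Removing finitely many $C$-points does not disconnect a tempered cover, so $\Pi_U$ has dense image in $\Pi_X$. Hence $M$ is normal. For $Y$ a Galois cover of $X$, let $Q_Y$ be the quotient of $\Delta_Y$ by the image of $M$. It is a quotient of the finitely generated group $\Delta:=\Pi_U/N_{T_0}$. We must show that the projective system $(Q_Y)$ is eventually constant.

By Lem.~\ref{lem:dec}(b), the image of $M$ in $\Delta_Y$ is generated by finite subgroups. So the quotient by this image of the tree of $\Delta_Y$ is again a tree, and $Q_Y$ acts on it with finite quotient graph. Stabilizers are images of decomposition groups of points of $U^\an$. They have order at most $m$, because the decomposition groups of $T_0$ lie in $N_{T_0}$.

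By \cite{Se}, II.2.6, there is then a homomorphism with free kernel from $Q_Y$ to the symmetric group on $m!$ letters. Let $\Lambda\subset\Delta$ be the intersection of the kernels of all homomorphisms from $\Delta$ to this finite group. It has finite index, and its image $\Lambda_Y$ in $Q_Y$ is free. The rank of $\Lambda_Y$ and its index in $Q_Y$ are bounded and nondecreasing in $Y$, so they are eventually constant. Since finitely generated free groups are Hopfian, the transition maps between the $Q_Y$ are eventually bijective.

Finally, the image of $f_*$ is open, hence closed. It contains the image of $\Pi_{T_0}$, whose closure has finite index.
\end{proof}

\subsection{Characterization of dominant morphisms}\label{sec:52}

\begin{theorem}\label{thm:main}
Let $S$ be a variety, $X$ a hyperbolic curve and $\alpha:\Pi_S\to\Pi_X$ a continuous homomorphism. The following conditions are equivalent:

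(a) $\alpha$ is open;

(b) $\alpha$ is non-degenerate;

(c) $\alpha$ is conjugate under $\Pi_X$ to $f_*$, for some $f\in\mathrm{Dom}(S,X)$.

\noindent The morphism $f$ in (c) is unique.
\end{theorem}

\begin{proof}
By Lem.~\ref{lem:open} and Lem.~\ref{lem:nd}(a), (c) implies (a), and (a) implies (b). Assume (b), and let $\sigma$ be as in Thm.~\ref{thm:rel}.

\emph{Step 1: function fields.} By Thm.~\ref{thm:rel} and Prop.~\ref{prop:gen}, the assignment
\[
\omega_a/\omega_b\mapsto\omega_{\alpha^*a}/\omega_{\alpha^*b}\qquad(a,b\in A)
\]
extends to a $\sigma$-semilinear embedding $\phi$ of $L_X$ into the union of the function fields of the projectivized tangent bundles of the covers of $S$. A rational map from a projective bundle to a curve of genus $\ge2$ factors through the base. So $\phi$ takes its values in the union $L_S$ of the function fields of the covers of $S_C$. By construction,
\begin{equation}\label{eq:equiv}
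\phi(\hat\alpha(\gamma)g)=\gamma\,\phi(g)\qquad(\gamma\in\hat\Pi_S,\ g\in L_X).
\end{equation}

\emph{Step 2: the morphism $f$.} Let $Y$ be large, with corresponding cover $T$ of $S$. Taking invariants in \eqref{eq:equiv}, we obtain a dominant $\sigma$-semilinear rational map $f$ from $S_C$ to $\bar X_C$, together with a lift from $T_C$ to $\bar Y_C$. As $\bar Y$ embeds in its Jacobian, Weil's extension theorem shows that the lift is a morphism. Hence so is $f$.

Suppose that $f(s)$ is a cusp. Choose a formal arc through $s$ on which $f$ is not constant. It lifts to every $T$. The order of $f$ along this arc is then divisible by the ramification index of every large $\bar Y$ above that cusp. These indices are unbounded, which is a contradiction. So $f$ maps $S_C$ to $X_C$.

By the de Franchis--Severi theorem, there are only finitely many dominant $\sigma$-semilinear morphisms $S_C\to X_C$. Therefore $f$ is defined over $\Qb$.

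\emph{Step 3: conjugacy.} By \eqref{eq:equiv}, $\alpha=\gamma^{-1}f_*\gamma$ for some $\gamma\in\hat\Pi_X$. To prove that $\gamma\in\Pi_X$, it suffices to show that its image in $\hat\Delta_Y$ lies in $\Delta_Y$, for every large $Y$.

By Lem.~\ref{lem:open}, the image of $f_*$ in $\Delta_Y$ contains a free normal subgroup $\Lambda$ of finite index of $\Delta_Y$. Its rank is at least 2, since $b(Y)\ge2$. Write the image of $\gamma$ as $\gamma_1\delta$, with $\gamma_1\in\hat\Lambda$ and $\delta\in\Delta_Y$. Then
\[
\gamma_1^{-1}\Lambda\gamma_1\subset\Delta_Y\cap\hat\Lambda=\Lambda .
\]
This subgroup is finitely generated and dense in $\hat\Lambda$, so it equals $\Lambda$ by M.~Hall's theorem. A free group of finite rank $\ge2$ is its own normalizer in its profinite completion (\cite{An}, Lem.~3.2.1). Hence $\gamma_1\in\Lambda$, and (c) follows.

\emph{Step 4: uniqueness.} Let $f_1,f_2$ both induce $\alpha$, and let $\phi_1,\phi_2:L_X\to L_S$ be corresponding embeddings. By functoriality of the Hodge--Tate map, both take $\omega_a/\omega_b$ to $\omega_{\alpha^*a}/\omega_{\alpha^*b}$. By Prop.~\ref{prop:gen}, they have the same image. So $g:=\phi_1^{-1}\phi_2$ is a semilinear automorphism of $L_X$ fixing all the ratios $\omega_a/\omega_b$.

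Since $\hat\Pi_X$ permutes these ratios and fixes $C$, it commutes with $g$. Thus $g$ preserves $C(X)$, and also the cusps, which are the branch points of $L_X$. It therefore defines an element of the kernel $N$ of $\Aut_{\Q_p}(X)\to\Out(\hat\Pi_X)$.

If $X$ is defined over a finite extension $K$ of $\Q_p$, then $G_K$ has finite index in $\Aut_{\Q_p}(X)$. It injects into $\Out(\hat\Pi_X)$ by \cite{HM}, Thm.~C. So $N$ is finite, and its image in the torsion-free group $G$ is trivial. Hence $g$ is $C$-linear. As it fixes generators of $L_X$, it is the identity, and $f_1=f_2$.
\end{proof}

\subsection{A stabilizer interpretation}\label{sec:53}

The group $\Out(\Pi_S)\times\Out(\Pi_X)$ acts on $\mathrm{OutHom}^{\mathrm{op}}(\Pi_S,\Pi_X)$ by pre- and post-composition.

\begin{corollary}\label{cor:stab}
(a) A variety $S$ dominates a Galois conjugate of a hyperbolic curve $X$ if and only if there is an open homomorphism $\Pi_S\to\Pi_X$.

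(b) Any open endomorphism of $\Pi_X$ is an automorphism.

(c) If $S$ is also a hyperbolic curve and $f_1,\dots,f_r\in\mathrm{Dom}(S,X)$, then
\[
\mathrm{Stab}_{\Out(\Pi_S)\times\Out(\Pi_X)}(f_{1*},\dots,f_{r*})
=\{(g,h)\in\Aut_{\Q_p}(S)\times\Aut_{\Q_p}(X):\ hf_i=f_ig\text{ for all }i\}.
\]
\end{corollary}

\begin{proof}
(a) is part of Thm.~\ref{thm:main}. (b) holds because a dominant morphism between two hyperbolic curves of the same type is an isomorphism. For (c), apply Thm.~\ref{thm:main} to the pairs $(S,S)$, $(X,X)$ and $(S,X)$, and use the compatibility of $f\mapsto f_*$ with composition.
\end{proof}

\begin{remark}
In Thm.~\ref{thm:main}, the target cannot be replaced by a product of hyperbolic curves. Let $X$ be defined over $\Q_p$, and let $\sigma\in G$ be nontrivial. One has $\Pi_{X\times X}=\Pi_X\times\Pi_X$ by \cite{L1}. The outer automorphism $(\mathrm{id},\sigma)$ of this group is not induced by a morphism. Indeed, by the uniqueness statement of Thm.~\ref{thm:main}, the two components of such a morphism would lie over different elements of $G$.
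\end{remark}

\end{document}
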